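\documentclass[12pt,a4paper,reqno]{amsart}

\usepackage[margin=2.8cm,footskip=1cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bfP}{\mathbf{P}}
\newcommand{\bfE}{\mathbf{E}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calY}{\mathcal{Y}}
\newcommand{\calZ}{\mathcal{Z}}
\newcommand{\betac}{\beta_{\mathrm{c}}}
\newcommand{\wired}{\mathrm{w}}
\newcommand{\free}{\mathrm{f}}
\newcommand{\IF}[1]{\mathbf{1}_{\{#1\}}}
\newcommand{\given}{\,|\,}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
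\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[The Aizenman--Higuchi theorem for finite-range ferromagnets]{The Aizenman--Higuchi theorem for\\finite-range Ising ferromagnets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider two-dimensional Ising ferromagnets with arbitrary periodic couplings of finite range, planar or not, at any temperature below the critical one. We show that every Gibbs state is a mixture of the two pure phases. In a box of size \(N\) with any boundary condition, the distance to such a mixture near the center is at most \(N^{-1/2}\), up to logarithmic factors.
\end{abstract}

\maketitle

\section{Introduction and results}

In two dimensions, an interface between two phases is expected to wander on the diffusive scale, whatever the details of the interaction and however the boundary condition tries to hold it in place. In infinite volume, this should leave no Gibbs states other than mixtures of the pure phases. Both statements fail in higher dimensions~\cite{Dobrushin,JL}.

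For the nearest-neighbor Ising model on \(\Z^2\), the fluctuations of the interface were first established by Gallavotti~\cite{Gallavotti} at low temperature. The classification of the Gibbs states at all temperatures is the theorem of Aizenman~\cite{Aizenman} and Higuchi~\cite{Higuchi}. It was extended to other planar lattices in~\cite{GH}, made quantitative in~\cite{CV}, and proved for the planar Potts model in~\cite{CDIV,GM}. In parallel, interfaces created by specific boundary conditions have been described in great detail. They converge to a Brownian bridge in the bulk~\cite{GI,CIV}, to a Brownian excursion along a wall~\cite{IOVW}, and to a pair of non-intersecting bridges at a first-order transition~\cite{DGO}.

These nonperturbative results all rely on planarity. A planar interface is a curve, it cuts the system into two parts with pure boundary conditions, and duality turns it into a connection in a subcritical model. All three features are lost when one adds a next-nearest-neighbor coupling, or stacks two copies of the lattice.

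For such models, much less is known. Dobrushin and Shlosman~\cite{DS} treated general finite-range interactions at very low temperature. Bricmont, Lebowitz and Pfister~\cite{BLP} showed that Dobrushin's boundary condition does not break translation invariance. Bodineau~\cite{Bodineau2} and Raoufi~\cite{Raoufi} classified the Gibbs states that are \emph{assumed} to be translation invariant. The extension of the Aizenman--Higuchi theorem to finite-range interactions is listed as an open problem, already for the Ising model, by Coquille, Duminil-Copin, Ioffe and Velenik~\cite{CDIV}.

In this paper we solve this problem for all periodic finite-range Ising ferromagnets and all \(T<T_{\mathrm c}\), with the optimal exponent in the rate of convergence. The proof does not describe the interfaces: we never determine their number, their shape or their surface tension. We only show that their total length is linear in the size of the box. Proposition~\ref{prop:coupling} then allows us to couple the system with its own translate so that, along a well-chosen circuit, the two differ at boundedly many sites. Translating everything inside such a circuit has a bounded cost. There are nearly \(N\) concentric circuits at which this can be done, which produces the factor \(N^{-1/2}\).

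Several ingredients come from earlier work. That a translation of bounded cost cannot change an extremal state is the idea behind~\cite{BLP,DS}. The coarse-graining is in the style of Pisztora~\cite{Pisztora}, and Section~\ref{sub:martingale} is close in spirit to the entropy method for Liouville theorems~\cite{BDKY}. The estimates on the ordered phase in Section~\ref{sec:Ising} have counterparts for the nearest-neighbor model in dimensions \(d\geq3\)~\cite{Bodineau1,Severo,DGR}. We prove them using an inequality of Lebowitz~\cite{Lebowitz}, the differentiation argument of Lebowitz and Pfister~\cite{LP}, disorder operators (see~\cite{ADTW} for their use in non-planar models) and double random currents, as in~\cite{ADS,DGR}.

\subsection{Notations and Conventions}

The letters \(c,C\) stand for positive constants that depend only on the model and the temperature. Their values may differ between occurrences.

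Let \(S\) be a finite set and let \(\V=\Z^2\times S\) be the set of \emph{sites}. The \emph{position} of a site is its component in \(\Z^2\). Distances \(|x-y|\) and \(d(x,A)\) are always measured between positions, in the supremum norm. We write \(B_n(z)=\{x\in\V:|x-z|\leq n\}\) and \(B_n=B_n(0)\).

The couplings \(J_{xy}=J_{yx}\geq0\) are invariant under the translations of \(\Z^2\) and have finite range. The \emph{edges} are the pairs \(e=\{x,y\}\) with \(J_e>0\), and we assume that they form a connected graph. No other symmetry is required. Examples are all irreducible finite-range ferromagnets on \(\Z^2\), and the slabs \(\Z^2\times\{0,\dots,k\}^{d-2}\).

Passing to a sublattice and enlarging \(S\), we may and do assume that \(|x-y|\leq1\) for every edge. By connectivity and periodicity, there is a constant \(D\) such that any two sites at distance at most \(1\) are joined by a path of at most \(D\) edges. For \(\Lambda\subset\V\), let \(E_\Lambda\) be the set of edges with at least one endpoint in \(\Lambda\).

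\subsection{Potts and Random-Cluster Model}

Let \(q\geq2\) be an integer and \(\beta>0\). The Potts measure in a finite set \(\Lambda\) with boundary condition \(\eta\in\{1,\dots,q\}^{\V}\) is
\[
\mu^\eta_\Lambda(\sigma)\propto\exp\Bigl(\beta\sum_{\{x,y\}\in E_\Lambda}J_{xy}\IF{\sigma_x=\sigma_y}\Bigr),\qquad \sigma=\eta\text{ outside }\Lambda .
\]
The Ising model is the case \(q=2\). A \emph{Gibbs state} is a probability measure on \(\{1,\dots,q\}^\V\) that has these measures as its conditional distributions. The \emph{pure phase} \(\nu_a\) is the limit of \(\mu^\eta_\Lambda\) with \(\eta\equiv a\). It is translation invariant.

We refer to~\cite{Grimmett} for the following facts. The random-cluster measure on a finite set of edges \(U\), with boundary condition \(\zeta\), is
\[
\Phi^\zeta_U(\omega)\propto q^{\kappa_\zeta(\omega)}\prod_{e\in\omega}(e^{\beta J_e}-1),\qquad\omega\subset U,
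\]
where \(\kappa_\zeta\) counts the clusters after the identifications prescribed by \(\zeta\). These measures have the domain Markov property and finite energy, and they increase with \(\zeta\). We write \(\Phi^\zeta_\Lambda\) when \(U=E_\Lambda\), and \(\Phi^\wired_\Lambda\) for the wired measure. We write \(\Phi^\free_\Lambda\) for the free measure on the edges with both endpoints in \(\Lambda\). Thus \(\Phi^\free_\Lambda\preccurlyeq\Phi^\zeta_\Lambda\preccurlyeq\Phi^\wired_\Lambda\).

The limit \(\Phi\) of the wired measures is ergodic, and \(\betac\) is its percolation threshold. One obtains \(\nu_a\) from \(\Phi\) by giving the color \(a\) to the infinite clusters and independent uniform colors to the finite ones.

The Edwards--Sokal measure \(\bbP^\eta_\Lambda\) is the law of the following pair \((\sigma,\omega)\). Sample \(\sigma\) from \(\mu^\eta_\Lambda\), and open each edge \(e\in E_\Lambda\) whose endpoints have the same color with probability \(1-e^{-\beta J_e}\). Then
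\begin{equation}\label{eq:ES}
\omega\sim\Phi^\wired_\Lambda(\,\cdot\given\calD_\eta),
\end{equation}
where \(\calD_\eta\) is the event that no open path joins two sites of \(\Lambda^c\) with different colors. Given \(\omega\), the clusters that do not meet \(\Lambda^c\) have independent uniform colors.

\subsection{Results}

We write \(\|\mu-\mu'\|_{B_s}\) for the total variation distance between the marginals of \(\mu\) and \(\mu'\) on \(B_s\).

\begin{theorem}\label{thm:AH}
Let \(q=2\) and \(\beta>\betac\). Every Gibbs state is of the form \(\alpha\nu_1+(1-\alpha)\nu_2\) with \(\alpha\in[0,1]\). In particular, all Gibbs states are translation invariant.
\end{theorem}

This is a consequence of an estimate in finite volume.

\begin{theorem}\label{thm:finite}
Let \(q=2\) and \(\beta>\betac\). There exists \(C\) with the following property. For any \(N\geq3\), any finite \(\Lambda\supset B_N\) and any boundary condition \(\eta\), there exists \(\alpha\in[0,1]\) such that, for all \(1\leq s\leq N\),
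\[
\bigl\|\mu^\eta_\Lambda-\alpha\nu_1-(1-\alpha)\nu_2\bigr\|_{B_s}\leq C\,\frac{s\,(\log N)^C}{\sqrt N}.
\]
\end{theorem}

The exponent \(1/2\) cannot be improved, already for the nearest-neighbor model with Dobrushin's boundary condition; see~\cite{CV}.

\subsection{Results in related settings}

Most of the proof applies to all \(q\), and uses only two properties of the random-cluster model. Given an integer \(L\), call \(z\in\Z^2\) \emph{good} if
\begin{itemize}
\item some open path joins \(B_L(z)\) to the complement of \(B_{5L}(z)\), and
\item any two sites of \(B_{2L}(z)\) that are connected to the complement of \(B_{4L}(z)\) are connected to each other inside \(B_{4L}(z)\).
\end{itemize}
This event depends only on the edges of \(E_{B_{5L}(z)}\). The two properties are mixing and local uniqueness:
\begin{enumerate}
\item[(M)] There exist \(C,\kappa>0\) such that \(\Phi^\wired_{B_n}(e\text{ open})-\Phi^\free_{B_n}(e\text{ open})\leq Ce^{-n^\kappa}\) for all \(n\geq1\) and \(e\in E_{B_0}\).
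\item[(U)] \(\displaystyle\lim_{L\to\infty}\inf_\zeta\Phi^\zeta_{B_{10L}}(0\text{ is good})=1\).
\end{enumerate}

\begin{theorem}\label{thm:Potts}
Let \(q\geq2\) and assume \textup{(M)} and \textup{(U)}. Then Theorems~\ref{thm:AH} and~\ref{thm:finite} hold, with mixtures of \(\nu_1,\dots,\nu_q\) in place of mixtures of \(\nu_1,\nu_2\).
\end{theorem}

\begin{theorem}\label{thm:MU}
If \(q=2\) and \(\beta>\betac\), then \textup{(M)} and \textup{(U)} hold.
\end{theorem}

Theorems~\ref{thm:AH} and~\ref{thm:finite} follow from these two statements.

\begin{remark}
For the nearest-neighbor Potts model on \(\Z^2\) with \(\beta>\betac\), both properties follow from duality and exponential decay in the dual model~\cite{BD}. Theorem~\ref{thm:Potts} thus gives a new proof of the classification in~\cite{CDIV}. For non-planar models with \(q\geq3\), it remains conditional.

The Gibbs state is unique whenever \(\Phi\) does not percolate. For the Ising model, the only value not covered is therefore \(\beta=\betac\), where uniqueness is expected. We do not address that case, nor interactions of infinite range.
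\end{remark}

\subsection{Organization of the Paper}

Section~\ref{sec:CG} sets up the coarse-graining and bounds the total length of the interfaces. In Section~\ref{sec:Explore} we reveal the interfaces and compare what remains with the pure phases. Section~\ref{sec:Proof} deduces that the finite-volume measure is almost invariant under translations, and proves Theorem~\ref{thm:Potts}. These three sections assume (M) and (U). Section~\ref{sec:Ising}, which is independent of them, proves Theorem~\ref{thm:MU}. A percolation lemma used in both parts is given in Appendix~\ref{app:Menger}.

\section{Coarse-Graining}
\label{sec:CG}

\subsection{Good and Sound Blocks}

A \emph{block} is a point of \(L\Z^2\), and two blocks are \emph{adjacent} if they are at distance \(L\). For a site \(x\), let \([x]\) be a nearest block. A block that is not good is \emph{bad}. A block is \emph{sound} if all blocks within distance \(40L\) of it are good, and \emph{unsound} otherwise. Soundness of \(z\) depends only on the edges of \(E_{B_{45L}(z)}\). We take \(L\geq D\), so that every block is sound when all edges are open.

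The \emph{core} of a good block \(z\) is the set of sites of \(B_{2L}(z)\) that are connected to the complement of \(B_{4L}(z)\). It meets \(B_L(z)\), and its sites are connected to each other inside \(B_{4L}(z)\). The cores of adjacent good blocks \(z,z'\) intersect: the starting point of an open path from \(B_L(z')\) to the complement of \(B_{5L}(z')\) belongs to both. Hence the cores along a path of good blocks lie in a single cluster.

Among any \(m\) blocks, a fixed proportion are at mutual distances larger than \(110L\). Applying (U) and the domain Markov property to these, one after the other, gives the following. For any \(\epsilon>0\), we can choose \(L\) so that, for all \(U\), \(\zeta\) and distinct blocks \(z_1,\dots,z_m\),
\begin{equation}\label{eq:Peierls}
\begin{aligned}
\Phi^\zeta_U(z_1,\dots,z_m\text{ are bad})&\leq\epsilon^m&&\text{if }E_{B_{10L}(z_i)}\subset U\text{ for all }i,\\
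\Phi^\zeta_U(z_1,\dots,z_m\text{ are unsound})&\leq\epsilon^m&&\text{if }E_{B_{50L}(z_i)}\subset U\text{ for all }i.
\end{aligned}
\end{equation}
The same bounds hold under \(\Phi\). The growth rates in the counting arguments below are numerical constants, independent of \(L\). We fix \(\epsilon\) small in terms of them, and then fix \(L\). From now on, \(c\) and \(C\) may depend on \(L\).

\begin{lemma}\label{lem:unique}
Suppose that \(E_{B_{2t}(x)}\subset U\). With \(\Phi^\zeta_U\)-probability at least \(1-Ce^{-ct}\), all open paths from \(B_t(x)\) to the complement of \(B_{2t}(x)\) lie in one cluster. Under \(\Phi\), with probability at least \(1-Ce^{-ct}\), they all lie in an infinite cluster.
\end{lemma}
\begin{proof}
Consider the blocks at distance between \(t+20L\) and \(2t-20L\) from \(x\). By~\eqref{eq:Peierls}, a path of bad blocks crosses this annulus with probability at most \(Ce^{-ct}\). Otherwise, the annulus contains a circuit of good blocks around \(x\). Any open path that crosses the annulus meets the core of one of them.

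Under \(\Phi\), a circuit of bad blocks surrounds \(B_{t/2}(x)\) with probability at most \(Ce^{-ct}\). Otherwise, an infinite path of good blocks starts next to \(B_{t/2}(x)\), so that an infinite cluster meets \(B_t(x)\).
\end{proof}

\subsection{The Total Length of the Interfaces}

A \emph{chain} is a sequence of distinct unsound blocks in which consecutive blocks are at distance at most \(150L\). It is a chain \emph{in \(\Lambda\)} if \(B_{60L}(z)\subset\Lambda\) for each of its blocks \(z\). Let \(Y_n\) be the number of blocks that lie on a chain in \(B_n\) with at least \(\log n\) elements.

\begin{lemma}\label{lem:length}
There exists \(C\) such that \(\bbP^\eta_{B_n}(Y_n>Cn)\leq e^{-n}\) for all large \(n\) and all \(\eta\).
\end{lemma}
\begin{proof}
If \(Y_n=m\), the counted blocks form at most \(m/\log n\) groups, each connected by steps of length at most \(150L\). The choice of one root in each group has at most \((Cn^2)^{m/\log n}\leq e^{3m}\) possibilities. The sizes and shapes of the groups contribute at most a numerical constant to the power \(m\). By~\eqref{eq:Peierls} and the choice of \(\epsilon\), we get \(\Phi^\wired_{B_n}(Y_n\geq m)\leq e^{-m}\).

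Closing the edges that leave \(B_n\) shows that \(\Phi^\wired_{B_n}(\calD_\eta)\geq e^{-Cn}\). The claim follows from~\eqref{eq:ES}.
\end{proof}

\section{Interfaces and Pure Phases}
\label{sec:Explore}

In this section, \(\Lambda=B_n\), the boundary condition \(\eta\) is arbitrary, and \(\bbP=\bbP^\eta_\Lambda\). All estimates are uniform in \(n\) and \(\eta\).

\subsection{Revealing the Interfaces}

For a set of blocks \(A\), let \(T(A)\) be the set of edges of \(E_\Lambda\) having an endpoint within distance \(100L\) of \(A\). Start from the set \(A=A_0\) of blocks \(z\) with \(B_{60L}(z)\not\subset\Lambda\). Call a block \(z\notin A\) \emph{condemned} if it is unsound in \emph{every} configuration that agrees with \(\omega\) on \(T(A)\). As long as there is a condemned block, add the first one, in some fixed order, to \(A\).

From now on, \(A\) denotes the final set. The edges of \(T(A)\) are called \emph{revealed}, and \(U=E_\Lambda\setminus T(A)\). We have:
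\begin{enumerate}[label=(E\arabic*)]
\item For each \(A'\), the event \(\{A=A'\}\) depends only on the edges of \(T(A')\).
\item Each block of \(A\setminus A_0\) is the start of a chain in \(\Lambda\), made of blocks of \(A\), that ends within distance \(150L\) of \(A_0\).
\item No block outside \(A\) is condemned.
\end{enumerate}
For (E2), note that a block is sound when all the edges around it are open. A condemned block must therefore depend on a revealed edge, so it lies within distance \(146L\) of the current set.

The \emph{regions} are the connected components of the set of blocks \(z\) with \(d(z,A)>80L\). The \emph{lining} of a region \(\calO\) consists of its blocks with \(d(z,A)=81L\); these are the blocks of \(\calO\) adjacent to its complement. By (E2), the set \(\{z:d(z,A)\leq80L\}\) is connected. The lining is the part of the outer boundary of this connected set that is visible from \(\calO\), so it is connected as well; see~\cite{Timar}.

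All edges that decide whether a block of the lining is good are revealed. By (E3), these blocks are good. Their cores therefore lie in a single cluster of revealed open edges, which we denote by \(\calK_\calO\).

A cluster of revealed open edges is \emph{distinguished} if it meets \(\Lambda^c\) or is one of the \(\calK_\calO\). Let \(\calF\) be the \(\sigma\)-algebra generated by \(A\), the states of the revealed edges and the colors of the distinguished clusters. Let \(a(x)\) be the color of \(\calK_\calO\) if \([x]\in\calO\), and set \(a(x)=1\) if \([x]\) lies in no region.

\subsection{The Conditional Measure}

We first check that the constraint \(\calD_\eta\) has no effect on the edges that are not revealed.

\begin{lemma}\label{lem:shield}
Given \(\calF\), the configuration on \(U\) has law \(\Phi^\zeta_U\) for some \(\zeta\). Given \(\calF\) and \(\omega\), the clusters of \(\omega\) that contain no distinguished cluster have independent uniform colors.
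\end{lemma}
\begin{proof}
Let \(v\) be an endpoint of an edge of \(U\). Then \(d(v,A)>100L\), so \([v]\) lies in a region \(\calO\), the same for both endpoints. Suppose that a revealed open path leads from \(v\) to a site whose block is not in \(\calO\). It passes through a site \(w\) such that \([w]\) is in the lining of \(\calO\). Since \(v\notin B_{4L}([w])\), the site \(w\) belongs to the core of \([w]\), and so \(v\in\calK_\calO\).

Hence the revealed cluster of \(v\) is either \(\calK_\calO\), or has all its blocks in \(\calO\) and is not distinguished. It follows that opening edges of \(U\) never joins two different distinguished clusters.

In particular, \(\calD_\eta\) is determined by the revealed edges, and the law of the colors of the distinguished clusters does not depend on the configuration on \(U\). The lemma now follows from~\eqref{eq:ES}, (E1) and the domain Markov property.
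\end{proof}

The revealed edges might a priori form a barrier between \(\calK_\calO\) and the bulk of the region. Property (E3) rules this out.

\begin{lemma}\label{lem:attach}
Let \([x]\in\calO\) and \(t=d(x,A)/8\). Then \(\bbP(B_t(x)\nleftrightarrow\calK_\calO\given\calF)\leq Ce^{-ct}\).
\end{lemma}
\begin{proof}
We work conditionally on \(\calF\) and may assume that \(t\) is large. Let \(H\) be the graph whose edges are those of \(U\) together with the revealed open ones. Let \(N_1\) and \(N_2\) be the \(\ell\)-neighborhoods in \(H\) of \(B_t(x)\) and \(\calK_\calO\), where \(\ell=2|B_{45L}|\).

We claim that
\begin{equation}\label{eq:ports}
B_L(z)\subset N_2\qquad\text{for all }z\in\calO\text{ with }d(z,A)=112L .
\end{equation}
Indeed, \(31\) steps from \(z\) toward the nearest block of \(A\) lead to a block of the lining. By (E3), some configuration compatible with the revealed edges makes all the blocks along the way good. In that configuration, an open path inside \(B_{45L}(z)\) joins \(\calK_\calO\) to \(B_L(z)\), and its edges belong to \(H\). Moreover, the sites of \(B_L(z)\) are joined to each other inside \(B_{4L}(z)\) by edges of \(U\). This proves~\eqref{eq:ports}.

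Take \(m=\lceil c_0t\rceil\), with \(c_0\) small. By Lemma~\ref{lem:Menger} and finite energy, it suffices to bound the probability that some set \(\calZ\) of fewer than \(m\) sites meets all open paths from \(N_1\) to \(N_2\).

Suppose that such a set exists. Call a block \(z\) \emph{usable} if it is good, \(d(z,A)\geq112L\) and \(B_{4L}(z)\cap\calZ=\varnothing\). Let \(\calY\) consist of the blocks within distance \(t/2\) of \(x\), and of those that can be reached from them by successive steps onto usable blocks. If \(\calY\) contained a block at distance \(112L\) from \(A\), the cores along the way would give an open path from \(B_t(x)\) to \(N_2\) avoiding \(\calZ\), by~\eqref{eq:ports}. So all blocks of \(\calY\) are at distance at least \(113L\) from \(A\).

The outer boundary of \(\calY\) therefore contains a circuit around \(x\), of length \(j\geq ct\), whose blocks are not usable and satisfy \(d(z,A)\geq112L\). At most \(81m\) of these blocks are within distance \(4L\) of \(\calZ\). For \(c_0\) small, at least half of them are thus bad. Each of them satisfies \(E_{B_{10L}(z)}\subset U\). By~\eqref{eq:Peierls}, such a circuit exists with probability at most \(\sum_{j\geq ct}j\,8^j\,2^j\epsilon^{j/2}\leq Ce^{-ct}\).
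\end{proof}

\subsection{Coupling with a Pure Phase}

Let \(\pi_a\) be the permutation of the colors that exchanges \(1\) and \(a\). It maps \(\nu_1\) to \(\nu_a\). From now on, \(\phi(t)\) denotes a function of the form \(Ce^{-t^{\kappa'}}\), where \(\kappa'\in(0,1)\) is a fixed small constant.

\begin{proposition}\label{prop:coupling}
One can couple \((\sigma,\omega)\sim\bbP\) with \(\tilde\sigma\sim\nu_1\) so that \(\tilde\sigma\) is independent of \(\calF\) and, for all \(x\),
\[
\bbP\bigl(\sigma_x\neq\pi_{a(x)}\tilde\sigma_x\bigm|\calF\bigr)\leq\phi(d(x,A)).
\]
\end{proposition}
\begin{proof}
We work conditionally on \(\calF\). Let \(\tilde\omega\sim\Phi\). On \(U\), the laws of \(\omega\) and \(\tilde\omega\) both lie between the free and the wired measure. Couple each of them monotonically with the same sample of the wired measure.

Let \((u_v)_{v\in\V}\) be independent uniform colors, and fix an ordering of the sites. In \(\tilde\omega\), give the color \(1\) to infinite clusters, and the color \(u_v\) to a finite cluster whose first site is \(v\). In \(\omega\), give the color \(\pi_{a(v)}u_v\) to a cluster with first site \(v\) that contains no distinguished cluster. By Lemma~\ref{lem:shield}, this defines \(\sigma\) and \(\tilde\sigma\) with the required laws.

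Let \(t=d(x,A)/8\), which we may assume to be large, and let \([x]\in\calO\). The function \(a\) is constant on \(B_{2t}(x)\), and all edges within distance \(4t\) of \(x\) are in \(U\). By (M) and monotonicity, \(\omega\) and \(\tilde\omega\) agree on \(E_{B_{2t}(x)}\), except with probability \(Ct^2e^{-t^\kappa}\). Suppose that they agree.

If the cluster of \(x\) is contained in \(B_{2t}(x)\), it is the same in both configurations, and \(\sigma_x=\pi_{a(x)}\tilde\sigma_x\). Otherwise, Lemmas~\ref{lem:unique} and~\ref{lem:attach} show that, outside an event of probability \(Ce^{-ct}\), the cluster of \(x\) is infinite in \(\tilde\omega\) and contains \(\calK_\calO\) in \(\omega\). In that case \(\tilde\sigma_x=1\) and \(\sigma_x=a(x)\).
\end{proof}

Let \(\theta\) be the translation by a unit vector \(\vec e\), so that \((\theta\sigma)_x=\sigma_{x+\vec e}\).

\begin{lemma}\label{lem:shift}
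There is a coupling of two samples \(\sigma,\sigma'\) of \(\mu^\eta_\Lambda\) and of the set \(A\) such that, for all \(x\),
\[
\bbP\bigl(\sigma_x\neq(\theta\sigma')_x\bigm|A\bigr)\leq\phi(d(x,A)).
\]
\end{lemma}
\begin{proof}
Given \(\calF\), take two copies \((\sigma,\tilde\sigma)\) and \((\sigma',\tilde\sigma')\) of the coupling in Proposition~\ref{prop:coupling}. Conditionally on \(\calF\), both \(\tilde\sigma\) and \(\theta\tilde\sigma'\) have law \(\nu_1\). We may therefore glue the two copies so that \(\tilde\sigma=\theta\tilde\sigma'\). It remains to note that \(a(x)=a(x+\vec e)\) when \(d(x,A)>100L\).
\end{proof}

\section{Proof of Theorem~\ref{thm:Potts}}
\label{sec:Proof}

Throughout this section, \(N\) is large, \(\mu=\mu^\eta_{B_N}\) and \(\bbP=\bbP^\eta_{B_N}\). We set
\[
k=\bigl\lceil(\log N)^{2/\kappa'}\bigr\rceil,\qquad n=\lfloor N/(2k)\rfloor,\qquad r_j=N-jk\quad(0\leq j\leq n).
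\]
In particular, \(\phi(k/8)\leq N^{-10}\). Let \(\calH_j\) be generated by the spins outside \(B_{r_j}\) and the edges outside \(E_{B_{r_j}}\). Given \(\calH_j\), the remaining variables have law \(\bbP^\sigma_{B_{r_j}}\).

\subsection{Regular Annuli}

Let \(X_j\) be the number of blocks that lie on a chain in \(B_{r_j}\setminus B_{r_{j+1}}\) with at least \(\log N\) elements. This variable is \(\calH_{j+1}\)-measurable. Call \(j<n\) \emph{regular} if
\[
\bbP(X_j\leq C_1k\given\calH_j)\geq\tfrac12 ,
\]
where \(C_1\) is the constant chosen in the next lemma.

\begin{lemma}\label{lem:regular}
If \(C_1\) is large enough, then at least \(n/2\) indices are regular, with probability at least \(1-N^{-10}\).
\end{lemma}
\begin{proof}
We have \(\sum_jX_j\leq Y_N\). By Lemma~\ref{lem:length}, for \(C_1\) large, at most \(n/10\) indices satisfy \(X_j>C_1k\), except with probability \(e^{-N}\). By Azuma's inequality, it follows that
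\[
\sum_{j<n}\bbP(X_j>C_1k\given\calH_j)\leq n/5,
\]
except with probability \(e^{-N}+e^{-cn}\). Each index that is not regular contributes more than \(1/2\) to this sum.
\end{proof}

Say that two probability measures \emph{overlap by \(c\)} if both are bounded below by a common measure of mass \(c\).

\begin{lemma}\label{lem:overlap}
There exists \(c>0\) such that, if \(j\) is regular, the conditional laws given \(\calH_j\) of the restrictions of \(\sigma\) and \(\theta\sigma\) to \(B_{r_{j+1}+2}\) overlap by \(c\).
\end{lemma}
\begin{proof}
Condition on \(\calH_j\) and apply Section~\ref{sec:Explore} in \(\Lambda=B_{r_j}\). Let \(A'\) be the set of blocks \(z\in A\) with \(r_{j+1}+k/4\leq|z|\leq r_j-k/4\). By (E2), each of them starts a chain that travels a distance at least \(k/8\) within the annulus. It is therefore counted in \(X_j\). Since \(j\) is regular, the event \(\{|A'|\leq C_1k\}\) has probability at least \(1/2\).

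Consider the sites \(x\) with \(r_{j+1}+3k/8\leq|x|\leq r_j-3k/8\). For these,
\[
\phi(d(x,A))\leq\phi(k/8)+\sum_{z\in A'}\phi(|x-z|).
\]
Under the coupling of Lemma~\ref{lem:shift}, and on the event \(\{|A'|\leq C_1k\}\), the expected number of such sites at which \(\sigma\) and \(\theta\sigma'\) differ is thus at most \(Ck\).

These sites form about \(k/4\) concentric rings. Hence there are a radius \(\rho\geq r_{j+1}+2\), with \(\rho\leq r_j-k/4\), and a constant \(C_2\), such that the event
\[
G=\bigl\{\sigma\text{ and }\theta\sigma'\text{ differ at no more than }C_2\text{ sites of }B_{\rho+1}\setminus B_\rho\bigr\}
\]
has probability at least \(1/4\). On \(G\), the Hamiltonians in \(B_\rho\) with boundary conditions \(\sigma\) and \(\theta\sigma'\) differ by a bounded amount. Thus \(\mu^{\theta\sigma'}_{B_\rho}\geq c\,\mu^\sigma_{B_\rho}\) as measures on the spins in \(B_\rho\), for some \(c\in(0,1)\).

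The laws of \(\sigma\) and \(\theta\sigma'\) in \(B_\rho\) are \(\bbE[\mu^\sigma_{B_\rho}]\) and \(\bbE[\mu^{\theta\sigma'}_{B_\rho}]\), respectively. Both are bounded below by \(c\,\bbE[\mathbf 1_G\,\mu^\sigma_{B_\rho}]\), which has mass at least \(c/4\).
\end{proof}

\subsection{Approximate Translation Invariance}
\label{sub:martingale}

\begin{proposition}\label{prop:invariance}
Let \(f\) be a function of the spins in \(B_{N/4}\) with values in \([0,1]\). Set \(p=\mu(f)\) and \(p'=\mu(f\circ\theta)\). Then
\[
\bigl(\sqrt p-\sqrt{p'}\bigr)^2\leq\frac{Ck}{N}\Bigl(p\log\frac1p+p'\log\frac1{p'}\Bigr)+N^{-10}.
\]
\end{proposition}
\begin{proof}
Consider the martingales \(M_j=\bbE[f\given\calH_j]\) and \(M'_j=\bbE[f\circ\theta\given\calH_j]\). Set
\[
\Delta_j=\Bigl(\sqrt{M_j}-\sqrt{M'_j}\Bigr)^2,\qquad h_j=\bbE[M_{j+1}\log M_{j+1}\given\calH_j]-M_j\log M_j\geq0,
\]
and define \(h'_j\) in the same way from \(M'\). Since \(M_n\leq1\), telescoping gives
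\begin{equation}\label{eq:entropy}
\sum_{j<n}\bbE[h_j]\leq p\log\frac1p,\qquad\sum_{j<n}\bbE[h'_j]\leq p'\log\frac1{p'}.
\end{equation}

We claim that
\begin{equation}\label{eq:onestep}
\Delta_j\leq C(h_j+h'_j)\qquad\text{if }j\text{ is regular.}
\end{equation}
Let \(B=B_{r_{j+1}+1}\) and \(g(\sigma)=\mu^\sigma_B(f)\). This function depends only on the spins in \(B_{r_{j+1}+2}\). The variable \(g(\sigma)\) is the conditional expectation of \(f\) given the spins outside \(B\). Likewise, \(g(\theta\sigma)\) is the conditional expectation of \(f\circ\theta\) given the spins outside \(B+\vec e\). Both boxes lie between \(B_{r_{j+1}}\) and \(B_{r_j}\). So, given \(\calH_j\), the two variables have means \(M_j\) and \(M'_j\), and they are conditional expectations of \(M_{j+1}\) and \(M'_{j+1}\).

Jensen's inequality and the bound \((\sqrt y-\sqrt m)^2\leq y\log(y/m)-y+m\) now yield
\[
\bbE\Bigl[\bigl(\sqrt{g(\sigma)}-\sqrt{M_j}\bigr)^2\Bigm|\calH_j\Bigr]\leq h_j,\qquad
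\bbE\Bigl[\bigl(\sqrt{g(\theta\sigma)}-\sqrt{M'_j}\bigr)^2\Bigm|\calH_j\Bigr]\leq h'_j .
\]
By Lemma~\ref{lem:overlap}, the conditional laws of \(g(\sigma)\) and \(g(\theta\sigma)\) overlap by \(c\). Integrating
\[
\Delta_j\leq2\bigl(\sqrt y-\sqrt{M_j}\bigr)^2+2\bigl(\sqrt y-\sqrt{M'_j}\bigr)^2
\]
in \(y\) against their common part proves~\eqref{eq:onestep}.

The function \((u,v)\mapsto(\sqrt u-\sqrt v)^2\) is convex, so \((\Delta_j)\) is a submartingale with values in \([0,1]\). Let \(\tau_i\) be the \(i\)-th regular index, or \(n\) if there is none. This is a stopping time, and therefore \(\Delta_0\leq\bbE[\Delta_{\tau_i}]\). We average over \(1\leq i\leq n/2\) and use Lemma~\ref{lem:regular}:
\[
\Delta_0\leq\frac Cn\,\bbE\Bigl[\sum_{j\text{ regular}}\Delta_j\Bigr]+N^{-10}.
\]
The result follows from~\eqref{eq:onestep} and~\eqref{eq:entropy}.
\end{proof}

\subsection{Conclusion}

We first prove the finite-volume estimate. By conditioning on the spins outside \(B_N\), it suffices to treat \(\Lambda=B_N\). Set
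\[
\lambda=\sqrt{k\log N/N},\qquad\rho=\lfloor c_1/\lambda\rfloor,
\]
with \(c_1\) a small constant. Apply Section~\ref{sec:Explore} in \(B_N\), and let \(\alpha_a=\bbP(a(o)=a)\), where \(o\) is a site at position \(0\). It is enough to show that
\begin{equation}\label{eq:goal}
\Bigl\|\mu-\sum_a\alpha_a\nu_a\Bigr\|_{B_s}\leq Cs\lambda\qquad\text{for }k\leq s\leq\rho/10 .
\end{equation}
Indeed, for larger \(s\) the bound is trivial, and for smaller \(s\) we use it with \(s=k\).

For a block \(z\), let \(H_z\) be the event that some chain starts within distance \(2s\) of \(z\), stays within distance \(4s\), and ends at distance more than \(3s\). Write \(p(z)=\bbP(H_z)\).

By (E2), \(d(0,A)>2s\) outside \(H_0\). In that case \(a(\cdot)\) is constant on \(B_s\). By Proposition~\ref{prop:coupling},
\begin{equation}\label{eq:TV}
\Bigl\|\mu-\sum_a\alpha_a\nu_a\Bigr\|_{B_s}\leq p(0)+Cs^2\phi(s)\leq p(0)+N^{-1}.
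\end{equation}
It remains to bound \(p(0)\), and we may assume that \(p(0)\geq2/N\).

The conditional probability of \(H_0\) given \(\sigma\) is a function of the spins in \(B_{5s}\), and its translates give those of the events \(H_z\). We apply Proposition~\ref{prop:invariance} to these translates. If \(p\geq1/N\) and \(p'\leq p\), both entropy terms are at most \(2p\log N\). Hence \(p\geq1/N\) always implies \(p'\geq(1-C\lambda)p\). Iterating this over at most \(2\rho\) unit steps, with \(c_1\) small enough, we obtain
\begin{equation}\label{eq:spread}
p(z)\geq p(0)/2\qquad\text{for all blocks }z\text{ with }|z|\leq\rho .
\end{equation}

On the other hand, let \(|z|\leq\rho\). On \(H_z\), at least \(cs\geq\log N\) blocks within distance \(4s\) of \(z\) are counted in \(Y_{3\rho}\). Each block is within distance \(4s\) of at most \(Cs^2\) blocks \(z\). Thus
\[
\sum_{|z|\leq\rho}\mathbf 1_{H_z}\leq Cs\,Y_{3\rho}.
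\]
Lemma~\ref{lem:length}, applied conditionally on the spins outside \(B_{3\rho}\), gives \(\bbE[Y_{3\rho}]\leq C\rho\). Together with~\eqref{eq:spread}, this yields \(c\rho^2p(0)\leq Cs\rho\), that is, \(p(0)\leq Cs\lambda\). In view of~\eqref{eq:TV}, this proves~\eqref{eq:goal}.

Finally, let \(\mu_\infty\) be a Gibbs state. It is an average of the measures \(\mu^\eta_{B_N}\). So, for each \(N\), there are weights \(\alpha^{(N)}_a\) such that, for every \(s\),
\[
\Bigl\|\mu_\infty-\sum_a\alpha^{(N)}_a\nu_a\Bigr\|_{B_s}\leq Cs(\log N)^CN^{-1/2}.
\]
Letting \(N\to\infty\) along a subsequence on which the weights converge shows that \(\mu_\infty\) is a mixture of \(\nu_1,\dots,\nu_q\).\qed

\section{The Ordered Phase of the Ising Model}
\label{sec:Ising}

In this section \(q=2\) and \(\beta>\betac\). We identify the colors with \(\pm1\), so that the Boltzmann weight is \(\exp(\sum K_{xy}\sigma_x\sigma_y)\) with \(K_{xy}=\beta J_{xy}/2\).

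Let \(g^+_\Lambda(u,v)\) and \(g^\free_\Lambda(u,v)\) be the two-point functions in \(\Lambda\) with plus and free boundary conditions. They are the probabilities that \(u\) and \(v\) are connected under \(\Phi^\wired_\Lambda\) (using the wiring) and under \(\Phi^\free_\Lambda\). Set
\[
\delta_\Lambda(u,v)=g^+_\Lambda(u,v)-g^\free_\Lambda(u,v)\geq0 .
\]
This quantity decreases with \(\Lambda\). Let \(m_\beta\) be the minimum over the sites of the magnetization in the plus phase. It is positive and nondecreasing on \((\betac,\infty)\), and \(g^+_\Lambda\geq m_\beta^2\) by the FKG inequality.

\subsection{Lebowitz' Inequality}

We use the inequality of~\cite{Lebowitz} in the following form.

\begin{lemma}\label{lem:Lebowitz}
Let \(g,g'\) be the two-point functions of two Ising models on the same finite set, with couplings and fields \(K\) and \(K'\) such that \(|K'|\leq K\) term by term. Let \(u=v_0,v_1,\dots,v_j\) be sites such that \(g(u,v_i)\geq b>0\) for all \(i\), and let \(s_1,\dots,s_j\in\{\pm1\}\). Then
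\[
\Bigl|1-s_1\cdots s_j\,\frac{g'(u,v_j)}{g(u,v_j)}\Bigr|\leq\frac1{b^2}\sum_{i=1}^j\bigl(g(v_{i-1},v_i)-s_i\,g'(v_{i-1},v_i)\bigr).
\]
Moreover, \(|g'|\leq g\).
\end{lemma}
\begin{proof}
Let \(\sigma,\sigma'\) be independent samples of the two models, and let \(\tau=\sigma\sigma'\). Given \(\tau\), the configuration \(\sigma\) is an Ising model with nonnegative couplings and fields. By Griffiths' inequality, for \(s=\pm1\),
\[
\bbE\bigl[(1\pm\tau_u\tau_v)(1-s\,\tau_v\tau_w)\,\sigma_v\sigma_w\bigr]\geq0 .
\]
Expanding the product gives
\[
g(v,w)-s\,g'(v,w)\geq\bigl|g(u,w)g'(u,v)-s\,g(u,v)g'(u,w)\bigr|.
\]
In particular, \(|g'|\leq g\). Take \((v,w,s)=(v_{i-1},v_i,s_i)\), divide by \(g(u,v)g(u,w)\), and sum over \(i\).
\end{proof}

Applied to the plus and free models, the lemma shows that, for any path \(\gamma\) from \(u\) to \(v\) in \(\Lambda\),
\begin{equation}\label{eq:path}
\delta_\Lambda(u,v)\leq m_\beta^{-4}\sum_{e\in\gamma}\delta_\Lambda(e).
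\end{equation}

\subsection{Long-Range Order with Free Boundary Condition}

\begin{lemma}\label{lem:LRO}
For any \(\beta_1>\betac\), there exist \(b,\varepsilon>0\) such that, for all large \(n\), all \(\beta\geq\beta_1\) and all finite \(\Lambda\supset B_{2n}\),
\[
g^\free_\Lambda(u,v)\geq b\qquad\text{for all }u,v\in B_{\varepsilon n}.
\]
\end{lemma}
\begin{proof}
Fix \(\beta_0\in(\betac,\beta_1)\). Let \(F(\beta)\) be the logarithm of the ratio of the plus and free partition functions in \(B_n\). Then \(0\leq F\leq Cn\) on \([\beta_0,\beta_1]\), and
\[
F'(\beta)\geq\frac12\sum_{e\subset B_n}J_e\,\delta_{B_n}(e).
\]
So there is a value \(\beta'\in[\beta_0,\beta_1]\), depending on \(n\), at which \(\sum_{e\subset B_n}\delta_{B_n}(e)\leq Cn\). We work at \(\beta'\).

For an edge \(e\subset B_{n/2}\) and \(|z|\leq n/2\), monotonicity in the volume gives \(\delta_{B_{2n}}(e)\leq\delta_{B_n}(e+z)\). Averaging over \(z\) yields \(\delta_{B_{2n}}(e)\leq C/n\).

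Two sites \(u,v\in B_{\varepsilon n}\) are joined by a path in \(B_{n/2}\) with at most \(C\varepsilon n\) edges. By~\eqref{eq:path}, \(\delta_{B_{2n}}(u,v)\leq C\varepsilon\). For \(\varepsilon\) small, it follows that \(g^\free_{B_{2n}}(u,v)\geq m_{\beta_0}^2/2\). The free two-point function increases with \(\beta\) and with \(\Lambda\), which concludes the proof.
\end{proof}

\subsection{The Disorder Operator}

Draw each edge as the straight segment between the positions of its endpoints. No edge passes through the point \(z_*=(\frac12,\frac14)\). Set \(s_e=-1\) if \(e\) meets the half-line \([\frac12,\infty)\times\{\frac14\}\), and \(s_e=1\) otherwise. For a set of edges \(F\), let \(s(F)=\prod_{e\in F}s_e\). A cycle \(F\) is \emph{odd} if \(s(F)=-1\), that is, if it winds an odd number of times around \(z_*\).

Let \(Z_\Lambda\) be the free partition function, and let \(Z'_\Lambda\) be the one with couplings \(s_eK_e\).

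\begin{lemma}\label{lem:disorder}
There exists \(c>0\) such that \(Z'_\Lambda/Z_\Lambda\leq e^{-cn}\) for all large \(n\) and all finite \(\Lambda\supset B_{2n}\).
\end{lemma}
\begin{proof}
Fix \(\beta_1\in(\betac,\beta)\), and let \(g,g'\) be the two-point functions of the two models. At any inverse temperature,
\[
-\frac{\mathrm d}{\mathrm d\beta}\log\frac{Z'_\Lambda}{Z_\Lambda}=\frac12\sum_{e\subset\Lambda}J_e\bigl(g(e)-s_e\,g'(e)\bigr),
\]
and all terms are nonnegative. Suppose that the inverse temperature is at least \(\beta_1\). Apply Lemma~\ref{lem:Lebowitz} around an odd cycle contained in \(B_{\varepsilon n}\), with \(v_j=u\) and \(b\) given by Lemma~\ref{lem:LRO}. The left-hand side equals \(2\), so the edges of the cycle contribute at least \(2b^2\) to \(\sum_e(g(e)-s_eg'(e))\).

The box \(B_{\varepsilon n}\) contains \(cn\) disjoint odd cycles. Indeed, for \(r>D+1\), follow the square \(\{|z|=r\}\), joining consecutive positions by paths of at most \(D\) edges. The resulting closed walk stays within distance \(D\) of the square and winds once around \(z_*\), so it contains an odd cycle.

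The derivative is therefore at least \(cn\) on \([\beta_1,\beta]\). As \(Z'_\Lambda\leq Z_\Lambda\) at \(\beta_1\), the claim follows by integration.
\end{proof}

\subsection{Mixing}

\begin{lemma}\label{lem:mixing}
For all \(n\geq2\) and \(e\in E_{B_0}\), we have \(\delta_{B_n}(e)\leq Ce^{-cn/\log n}\).
\end{lemma}
\begin{proof}
Let \(e=\{x,y\}\). Fix a finite connected set \(W\supset B_1\) and let \(\Lambda=\bigcup_{|z|\leq n}(W+z)\). Since \(B_n\subset\Lambda\subset B_{n+C}\), it suffices to bound \(\delta_\Lambda(e)\). The advantage of \(\Lambda\) is that any two of its sites at bounded distance are joined by a path of bounded length inside \(\Lambda\).

\smallskip\noindent\emph{Step 1: random currents.}
Under \(\bfP\), let \(\mathbf n_1\) be a sourceless random current for the free model in \(\Lambda\). Let \(\mathbf n_2\) be an independent random current for the plus model, with sources \(\{x,y\}\). Let \(\omega\) be the set of edges inside \(\Lambda\) on which \(\mathbf n_1+\mathbf n_2>0\). The switching lemma~\cite[Lemma~2.2]{ADS} states that \(g^\free_\Lambda(x,y)=g^+_\Lambda(x,y)\,\bfP(x\leftrightarrow y\text{ in }\omega)\). Hence
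\begin{equation}\label{eq:switch}
\delta_\Lambda(e)\leq\bfP(x\nleftrightarrow y\text{ in }\omega).
\end{equation}
Let \(F_i\) be the set of edges inside \(\Lambda\) on which \(\mathbf n_i\) is odd. We use three immediate consequences of the current weights \(\prod_fK_f^{\mathbf n(f)}/\mathbf n(f)!\).
\begin{enumerate}[label=(\roman*)]
\item \(F_1\) is an even subgraph, chosen with probability proportional to \(\prod_{f\in F_1}\tanh K_f\).
\item Given \(\mathbf n_1+\mathbf n_2\), the set \(F_1\) is uniform among the even subgraphs of \(\omega\).
\item Given \(F_1\) and \(F_2\), the edges \(f\notin F_1\cup F_2\) belong to \(\omega\) independently, with probability \(1-\cosh^{-2}K_f\).
\end{enumerate}

\smallskip\noindent\emph{Step 2: odd cycles are hard to destroy.}
We claim that, for any fixed set of edges \(T\),
\begin{equation}\label{eq:noodd}
\bfP(\omega\setminus T\text{ contains no odd cycle})\leq e^{C|T|-cn}.
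\end{equation}
The even subgraphs of \(\omega\) form a vector space over \(\Z/2\Z\). Those that avoid \(T\) form a subspace of codimension at most \(|T|\). On this subspace, \(s(\cdot)\) is a character, which is trivial exactly when \(\omega\setminus T\) contains no odd cycle. By (ii),
\[
\bfE\bigl[s(F_1)\IF{F_1\cap T=\varnothing}\bigm|\mathbf n_1+\mathbf n_2\bigr]\geq2^{-|T|}\,\IF{\omega\setminus T\text{ contains no odd cycle}} .
\]
By (i) and the high-temperature expansion, the expectation of the left-hand side is \(\bfP(F_1\cap T=\varnothing)\) times the ratio \(Z'/Z\) for the model in which the edges of \(T\) are removed. This ratio is at most \(e^{C|T|}Z'_\Lambda/Z_\Lambda\). Now~\eqref{eq:noodd} follows from Lemma~\ref{lem:disorder}.

\smallskip\noindent\emph{Step 3: conclusion.}
Condition on \(F_1\) and \(F_2\), and assume that \(F_2\) does not connect \(x\) to \(y\). By parity, \(F_2\) contains paths \(\gamma_1\) and \(\gamma_2\) from \(x\) and \(y\) to sites having a neighbor outside \(\Lambda\).

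Extend \(\gamma_i\) to a planar curve from \(z_*\) to infinity, by adding a segment at its start and an outward half-line at its end. Any odd cycle in \(\Lambda\) intersects this curve. The added pieces have bounded length inside the convex hull of \(\Lambda\). Hence, for a suitable constant \(\ell\), every odd cycle in \(\Lambda\) meets both \(N_1\) and \(N_2\), where \(N_i\) is the \(\ell\)-neighborhood of \(\gamma_i\) in the graph \(\Lambda\). In particular, if a set of sites \(\calZ\) meets all open paths from \(N_1\) to \(N_2\), then \(\omega\setminus E_\calZ\) contains no odd cycle.

By (iii), Lemma~\ref{lem:Menger} applies to \(\gamma_1\) and \(\gamma_2\). We average over \(F_1,F_2\) and use~\eqref{eq:noodd} with a union bound over \(\calZ\). For any \(m\geq1\), this gives
\[
\bfP(x\nleftrightarrow y\text{ in }\omega)\leq e^{-cm}+(Cn^2)^m\,e^{Cm-cn}.
\]
Choose \(m=\lceil c_2n/\log n\rceil\) with \(c_2\) small, and recall~\eqref{eq:switch}.
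\end{proof}

\subsection{Proof of Theorem~\ref{thm:MU}}

By the Edwards--Sokal coupling, the difference in (M) equals \(\frac12(1-e^{-\beta J_e})\,\delta_{B_n}(e)\). So (M) follows from Lemma~\ref{lem:mixing}, with \(\kappa=1/2\).

We turn to (U). By (M), any measure \(\Phi^\zeta_{B_{10L}}\) can be coupled with \(\Phi\) so that the two configurations agree on \(E_{B_{5L}}\), except with probability \(CL^2e^{-\sqrt L}\). By ergodicity, \(\Phi(B_L\leftrightarrow\infty)\to1\). This takes care of the first condition in the definition of a good block.

For the second, let \(u,v\in B_{2L}\). Let \(I\) be the event that \(u\) and \(v\) are connected inside \(B_{4L}\), and let \(O\) be the event that both are connected to its complement. The events \(I\) and \(I\cup O\) are increasing, and they depend only on \(E_{B_{4L}}\). Hence
\[
\Phi^\zeta_{B_{10L}}(O\setminus I)\leq\Phi^\wired_{B_{4L}}(I\cup O)-\Phi^\free_{B_{4L}}(I)=\delta_{B_{4L}}(u,v).
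\]
Join \(u\) to \(v\) by a path in \(B_{3L}\) with at most \(CL\) edges. By~\eqref{eq:path}, Lemma~\ref{lem:mixing} and monotonicity in the volume, \(\delta_{B_{4L}}(u,v)\leq CLe^{-\sqrt L}\). A union bound over \(u\) and \(v\) proves (U).\qed

\appendix

\section{Connections and Small Cuts}
\label{app:Menger}

Let \(H\) be a finite graph with degrees at most \(\Delta\). Let \(\omega\) be a random set of open edges such that each edge is open with probability at least \(p>0\), conditionally on all the others. Let \(K_1,K_2\) be sets of vertices, and let \(N_1,N_2\) be their \(\ell\)-neighborhoods in \(H\). Let \(\calS_m\) be the event that some set of fewer than \(m\) vertices meets every open path from \(N_1\) to \(N_2\). Paths reduced to a single vertex are allowed.

\begin{lemma}\label{lem:Menger}
There exists \(c=c(\Delta,p,\ell)>0\) such that, for all \(m\geq1\),
\[
\bbP(K_1\nleftrightarrow K_2)\leq e^{-cm}+\bbP(\calS_m).
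\]
\end{lemma}
\begin{proof}
Call an edge \emph{inner} if both its endpoints are in \(N_1\), or both are in \(N_2\). Every path from \(N_1\) to \(N_2\) contains one that uses no inner edge. So \(\calS_m\) depends only on the edges that are not inner, and we condition on these.

If \(\calS_m\) fails, Menger's theorem provides \(m\) vertex-disjoint open paths from \(N_1\) to \(N_2\) that use no inner edge. To each of them, attach a geodesic from its first vertex to \(K_1\) and a geodesic from its last vertex to \(K_2\). These use at most \(2\ell\) edges, all of them inner.

Since the paths are disjoint, each edge belongs to a bounded number of these geodesics. We can thus select at least \(c'm\) paths whose attached edge sets are pairwise disjoint, where \(c'=c'(\Delta,\ell)>0\). If one of these sets is entirely open, then \(K_1\leftrightarrow K_2\). The conditional probability that none of them is entirely open is at most \((1-p^{2\ell})^{c'm}\).
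\end{proof}

\end{document}
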